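\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oT}{\overline{T}}

\begin{document}
\title{Almost hyperbolic surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\epsilon>0$ we construct a closed surface bundle over a surface which has a Riemannian metric with all sectional curvatures within $\epsilon$ of $-1$. The monodromies are convex cocompact surface groups, and their limit sets are invariant circles of cobounded foliations.
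\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Thurston, a surface bundle over the circle with pseudo-Anosov monodromy is a hyperbolic manifold. It is an old problem to decide how much of this survives when the base is a closed surface. One can ask that the total space be atoroidal, that its fundamental group be Gromov hyperbolic, that it be negatively curved, or that it have constant curvature $-1$. The last property is conjectured never to hold \cite{Reid}.

The second property is tied to Teichm\"uller theory. Farb and Mosher \cite{FM} showed that it forces the monodromy to be a \emph{convex cocompact} subgroup of the mapping class group $\Mod(S)$ of the fibre. The limit set is then a circle of cobounded foliations in $\PMF(S)$. Leininger and Schleimer \cite{LS} found circles of cobounded foliations. Chaika and Hensel \cite{CH,CH2} proved that in large genus the cobounded foliations form a path-connected set, and asked whether some circle in it is invariant under a group that is not free \cite[Question~4]{CH}.

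As for bundles, Kent and Leininger \cite{KL} constructed the first atoroidal ones. Dowdall, Durham, Leininger, Russell and Sisto \cite{DDLRS} showed that certain toroidal ones are hierarchically hyperbolic. In a related direction, Lin and Martelli \cite{LM} built symplectic $4$--manifolds that map to a surface with simple singularities and are hyperbolic orbifolds with cone angle $\pi$.

We show that surface bundles over surfaces come arbitrarily close to having constant curvature.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is a smooth fibre bundle $S\to X\to S'$, with $S$ and $S'$ closed oriented surfaces of genus at least $2$, and a smooth Riemannian metric on $X$ whose sectional curvatures all lie in $(-1-\epsilon,-1+\epsilon)$. Moreover, the curvature is exactly $-1$ outside a set of volume at most $\epsilon\operatorname{Vol}(X)$.
\end{thm}

This does not produce a hyperbolic surface bundle. It does show that no pinching constant separates surface bundles from hyperbolic $4$--manifolds. It also answers the question of Chaika and Hensel, for the surfaces $S$ which occur as fibres.

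\begin{cor}\label{cor:main}
For every $\epsilon>0$ there are a closed surface $S$ and a convex cocompact closed surface subgroup of $\Mod(S)$ such that:
\begin{enumerate}
\item its limit set is an embedded circle of cobounded foliations;
\item the associated extension of $\pi_1(S)$ is Gromov hyperbolic, and its boundary is a $3$--sphere of conformal dimension less than $3+\epsilon$.
\end{enumerate}
\end{cor}

The manifolds $X$ are symplectic \cite{Thurston}, so they have non-zero Seiberg--Witten invariants \cite{Taubes}. Thus the vanishing which LeBrun \cite{LeBrun} conjectured for hyperbolic $4$--manifolds fails under every pinching hypothesis short of constant curvature.

\subsection*{Proof Strategy and Structure of this Article}
We start from the fact, which appears in work of Martelli \cite{Martelli}, that a product of two surfaces becomes a cusped hyperbolic manifold once suitable tori are removed. Filling the cusps along other slopes gives surface bundles, but each of them contains essential tori.

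To avoid these we let the fibre have cone points of order two. The cusp sections are then products of a pillowcase and a circle. If the cone points are forgotten, such a section is $S^2\times S^1$. It can be filled by $D^3\times S^1$, which has the shape of a tube around a closed geodesic. We look for a finite orbifold cover with four properties.
\begin{enumerate}
\item Every cusp section is still a pillowcase times a circle.
\item The fibration extends over the fillings.
\item The singular surfaces are far apart.
\item The pillowcases are large, and have bounded shape.
\end{enumerate}
Given (3), the cone angles can be opened up in the manner of Gromov and Thurston \cite{GT}. Given (4), the cusps can be closed by slow warping in the manner of Farrell and Jones \cite{FJ}.

The main difficulty is that (1) and (3) pull in opposite directions. The singular set has to be very sparse, and yet it has to enter every single cusp. So the cover must be far from regular, and we build it by cutting and pasting.

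Section~\ref{sec:product} describes the orbifold, and shows that covers with (1) and (2) yield surface bundles. Section~\ref{sec:quotient} uses group-theoretic Dehn filling to find a virtually free quotient of the orbifold group in which the cusps stay independent. In Section~\ref{sec:chains} we work in that quotient to arrange (1), (2) and (3). Section~\ref{sec:dihedral} adds (4), and Section~\ref{sec:metric} constructs the metric.

\subsection*{Further Questions}
Our fibres have very large genus, and we have no useful bound for it.

\begin{ques}
Does Theorem~\ref{thm:main} hold with a fibre $S$ which is independent of $\epsilon$?
\end{ques}

One can also ask for a canonical metric.

\begin{ques}
Does some surface bundle over a surface carry an Einstein metric of negative sectional curvature?
\end{ques}

Finally, our starting point is a coincidence special to dimension four.

\begin{ques}
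Are there almost hyperbolic closed manifolds of every dimension $n\geq 5$ which are fibre bundles with surface fibres?
\end{ques}

\section{Tori in a product of surfaces}\label{sec:product}

\subsection{A right-angled polytope}
Indices are taken modulo $5$. Let $F_0$ be a pentagon with sides $f_i$, where $f_i$ is adjacent to $f_{i\pm1}$. Let $B_0$ be a pentagon with sides $b_i$, where $b_i$ is adjacent to $b_{i\pm2}$. With this labelling, the five square faces $f_i\times b_i$ of $F_0\times B_0$ are pairwise disjoint. Cutting them off gives a simple polytope $Q_0$. It has five new cubical facets, and ten old facets which we again call $f_i,b_i$.

The non-adjacent pairs of old facets are
\[ \{f_i,f_{i+2}\},\qquad \{b_i,b_{i+1}\},\qquad \{f_i,b_i\}. \]
They are the edges of the Petersen graph. Let $W$ be the right-angled Coxeter group on the generators $f_i,b_i$ in which all other pairs commute.

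There is a right-angled polytope $Q\subset\HH^4$ of finite volume with ten facets, whose non-adjacency graph is the Petersen graph \cite{PV}. So $W$ is a lattice with fundamental domain $Q$. The five ideal vertices of $Q$ have stabilisers
\[ W_i=\langle f_i,b_i\rangle\times\langle f_{i-1},f_{i+1}\rangle\times\langle b_{i-2},b_{i+2}\rangle\cong D_\infty^3 . \]
Truncating these vertices gives a polytope combinatorially equivalent to $Q_0$. Indeed, in both polytopes a set of facets meets if and only if it meets pairwise, and the $i$-th cube is adjacent to the six facets listed in $W_i$. The two polytopes are therefore diffeomorphic as manifolds with corners, and so are the associated reflection orbifolds \cite{Davis}.

\subsection{The lattice and its cusps}
Realise $F_0,B_0$ as right-angled hyperbolic pentagons, with reflection groups $W_F,W_B$. There is an obvious surjection $W\to W_F\times W_B$. Consider the homomorphism $W_F\times W_B\to(\ZZ/2)^7$ which sends $f_1,f_2$ to the first basis vector, $f_3,f_4,f_5$ to the second, and the $b_i$ to the other five. Its kernel is a product $\Delta\times G$. We let $\Gamma\lhd W$ be the preimage of $\Delta\times G$.

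The quotient $B=\HH^2/G$ is a closed oriented surface. The preimage of the side $b_i$ in $B$ is a union of disjoint simple closed geodesics, the \emph{curves of type $i$}. Together they bound a subsurface, made of the pentagons reached by an even number of reflections $b_i$.

The quotient $F=\HH^2/\Delta$ is an oriented orbifold with four faces, ten edges and eight vertices. It is a sphere with six cone points of order two. These lie over the corners $f_1\cap f_2$, $f_3\cap f_4$ and $f_4\cap f_5$. Every side of $F_0$ contains one of these corners. Hence the preimage of $f_i$ is a union of disjoint geodesic arcs, each joining two distinct cone points. We call them the \emph{slits of type $i$}. Each cone point is an endpoint of exactly two slits.

By the previous subsection, $\HH^4/\Gamma$ with its cusps truncated is obtained from $F\times B$ by removing a regular neighbourhood of $e\times a$, for every slit $e$ and curve $a$ of the same type. We write such a neighbourhood as
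\begin{equation}\label{eq:nbhd}
D_e\times[-1,1]\times a,
\end{equation}
where $D_e\subset F$ is a disc around $e$ and $[-1,1]\times a\subset B$ is a collar.

Every finite subgroup of $W$ is conjugate into one generated by commuting generators. It follows that a non-trivial finite subgroup of $\Gamma$ has order two, and is generated by a $W$--conjugate of $f_1f_2$, $f_3f_4$ or $f_4f_5$. These elements rotate $\HH^4$ by $\pi$ about a plane, and we call them \emph{half-turns}.

A \emph{cusp group} is a $W$--conjugate of some $\Gamma\cap W_i$. It has the form
\[ P=\big(\langle m,c\rangle\rtimes\langle x\rangle\big)\times\langle w\rangle\cong(\ZZ^2\rtimes\{\pm1\})\times\ZZ , \]
where $x$ is a half-turn. For $\Gamma\cap W_i$ we have $m=(f_ib_i)^2$ and $w=(b_{i-2}b_{i+2})^2$, and $c$ is the least positive power of $f_{i-1}f_{i+1}$ in $\Gamma$. These three translations are mutually orthogonal, and $P$ determines each up to inversion. In terms of \eqref{eq:nbhd}, the element $m$ is a meridian of $e\times a$, the element $c$ is the loop $\partial D_e$, and $w$ is the loop $a$.

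\subsection{From good subgroups to surface bundles}

\begin{defin}\label{def:good}
A subgroup $K<\Gamma$ of finite index is \emph{good} if for every cusp group $P$ we have
\[ K\cap P=\big(\Lambda\rtimes\langle x'\rangle\big)\times\langle w^n\rangle , \]
where $x'$ is a half-turn, $n\geq1$, and $\Lambda<\langle m,c\rangle$ satisfies $\Lambda\cdot\langle c\rangle=\langle m,c\rangle$.
\end{defin}

Suppose that $K$ is good. The singular set of $\HH^4/K$ is a union of disjoint surfaces with cone angle $\pi$. Doubling the angular coordinate about them makes the underlying space a smooth manifold. By uniqueness of tubular neighbourhoods, its diffeomorphism type depends only on the smooth orbifold.

Each cusp section is the product of the pillowcase $\RR^2/(\Lambda\rtimes\langle x'\rangle)$ with a circle, so it becomes $S^2\times S^1$. Let $X_K$ be the closed manifold obtained by truncating the cusps and attaching a copy of $D^3\times S^1$ to each boundary component. It does not depend on the attaching maps, since every diffeomorphism of $S^2\times S^1$ extends over $D^3\times S^1$ \cite{LP}.

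\begin{prop}\label{prop:bundle}
If $K$ is good, then $X_K$ is a smooth bundle of closed connected oriented surfaces over a finite cover of $B$.
\end{prop}
\begin{proof}
The truncated orbifold $\HH^4/K$ maps to $B$ through $F\times B$. The singular surfaces cover parts of the sections $\{\mathrm{pt}\}\times B$. If we take their normal discs inside the fibres, this map is a submersion of the underlying manifold. We extend it over the fillings.

A boundary component is a product $Z\times\hat a$. Here $\hat a$ is a circle covering $a$, and $Z$ is a sphere covering the orbifold $\partial(D_e\times[-1,1])$. The sheets of the latter cover are indexed by $\langle m,c\rangle/\Lambda$. Since $K$ is good, $c$ permutes them transitively. So the preimage of $\partial D_e\times[-1,1]$ is a single annulus. Its complement in the sphere $Z$ consists of two discs, one over each of $D_e\times\{\pm1\}$.

We can therefore identify $Z$ with $\partial(D^2\times[-1,1])$, respecting the maps to $[-1,1]$. Attach $D^2\times[-1,1]\times\hat a$, and map it to the collar $[-1,1]\times a$ by forgetting the first factor. This gives a submersion $X_K\to B$ with oriented fibres. It is a fibre bundle because $X_K$ is compact. The components of its fibres are parametrised by a finite cover of $B$.
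\end{proof}

\section{From a splitting to a virtually free quotient}\label{sec:quotient}

\subsection{A tree transverse to the cusps}
We first split $\Gamma$ along hypersurfaces which cross every cusp in the direction of $c$.

\begin{lem}\label{lem:tree}
There are an action of $\Gamma$ on a tree $T$ and a homomorphism $\varphi\colon\Gamma\to\ZZ/2*\ZZ/2*\ZZ/2$ with the following properties.
\begin{enumerate}
\item There is one orbit of vertices, there are finitely many orbits of edges, and each edge is inverted by some element.
\item A vertex stabiliser $H$ is finitely generated, undistorted, and contained in $\ker\varphi$.
\item No half-turn lies in $\ker\varphi$. In each cusp group, $\varphi(m)=\varphi(w)=1$ and $\varphi(c)$ has infinite order.
\item The stabiliser of any vertex in any cusp group is a direct summand of $\langle m,w\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
Join two cone points of $F$ by an edge if no slit joins them. This graph has six vertices, each of degree at least three, so it has a perfect matching. Choose three disjoint simple arcs $\gamma_1,\gamma_2,\gamma_3$ in $F$ which realise the matching, and make them geodesic. Their complement is a pair of pants.

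Killing the fundamental group of this pair of pants maps $\Delta$ onto $\ZZ/2*\ZZ/2*\ZZ/2$. The rotations about both ends of $\gamma_j$ go to conjugates of the $j$-th generator. Let $\varphi$ be the composition with $\Gamma\to\Delta$. The elements $m,w$ are trivial in $\Delta$. The element $c$ maps to the product of the rotations about the ends of a slit. Their images are non-conjugate involutions in the free product, so $\varphi(c)$ has infinite order. This proves (3).

\smallskip
\textit{The tree.} Let $C_F,C_B,C_W$ be the Davis cube complexes of $W_F,W_B,W$. Let $C$ be the CAT(0) cube complex dual to the following lines in $\HH^2$: the walls of $W_F$, and the lifts of the $\gamma_j$. The group $\Delta$ acts properly and cocompactly on $C$ \cite{Sageev}. Collapsing the $\gamma$--hyperplanes gives a surjection $C\to C_F$, under which preimages of cubes are convex.

Remove from $C_F\times C_B$ each open cube which has edges of both types $f_i$ and $b_i$ for some $i$. Call the result $Y_0$, and let $Y_1\subset C\times C_B$ be its preimage. The natural map $C_W\to Y_0$ is a regular covering. Let $Y\to Y_1$ be its pullback. Then $\Gamma$ acts properly and cocompactly on $Y$, and freely on its vertices.

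The map $Y\to C_W$ has contractible preimages of cubes, so $Y$ is simply connected. Its links are obtained from flag complexes by deleting some edges, together with the simplices containing them, so they are flag. Thus $Y$ is CAT(0). Its $\gamma$--hyperplanes are pairwise disjoint, and we let $T$ be their dual tree.

In forming $Y_1$ we removed no edge, and no square meeting a $\gamma$--hyperplane. So the $\gamma$--hyperplanes of $C\times C_B$ and their complementary regions stay connected in $Y_1$. The deck group of $Y\to Y_1$ permutes the lifts of each of them transitively. Now (1) follows, because $F\setminus\bigcup\gamma_j$ is connected and the rotation about an end of $\gamma_j$ exchanges the two sides of its lift. The group $H$ acts cocompactly on a convex subcomplex of $Y$, and it maps into a conjugate of the pair of pants group. This gives (2).

\smallskip
\textit{Cusp groups.} By (2) and (3), an element of $P$ which fixes a vertex lies in $\langle m,w\rangle$. In particular $c$ has an axis, on which $\langle m,w\rangle$ acts by translations. These translations are trivial. Otherwise $gc^j$ would fix the axis for some $g\in\langle m,w\rangle$ and $j\neq0$. So $\langle m,w\rangle$ fixes a vertex. To prove (4), it now suffices to show that if $g\in\Gamma_0=\ker(\Gamma\to\Delta)$ and $g^n$ preserves a hyperplane of $Y$ for some $n\geq1$, then so does $g$.

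Label each edge of $Y$ by the hyperplane of $C$ that it crosses or, if there is none, by its type $b_i$. Let $W'$ be the right-angled Coxeter group on the labels, with the following commuting pairs: crossing hyperplanes of $C$; the pairs $b_i,b_{i\pm2}$; and $b_i$ with any hyperplane of $C$ that is not of type $f_i$. Edges at a vertex of $Y$ have distinct labels, and they span a square exactly when their labels commute. So reading labels embeds $Y$ as a convex subcomplex of the Davis complex of $W'$.

The group $\Gamma_0$ preserves labels, so this embedding is equivariant for an injection $\Gamma_0\to W'$. A path from a vertex to one of its $\Gamma_0$--translates reads each label an even number of times. Hence $\Gamma_0<[W',W']$. The group $[W',W']$ embeds in a right-angled Artin group \cite{HW1}, so roots in it are unique \cite{DK}. The stabiliser of a hyperplane in $W'$ is conjugate to a standard subgroup, and is therefore the image of a retraction $r$. If it contains $g^n$, then $r(g)^n=g^n$, and so $g=r(g)$.
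\end{proof}

\subsection{Dehn filling}
Let a group $\Pi$ be hyperbolic relative to $P_1,\dots,P_n$. A \emph{filling} is the quotient of $\Pi$ by the normal closure of subgroups $N_j\lhd P_j$. A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_j$ avoid a certain finite set of non-trivial elements. We use three known results.

\begin{thm}[{Osin \cite[Theorem~1.1]{Osin}; see also \cite{GM1}}]\label{thm:osin}
Let $\mathcal F\subset\Pi\setminus\{1\}$ be finite. In every sufficiently long filling the groups $P_j/N_j$ embed, the filling is hyperbolic relative to them, and no element of $\mathcal F$ becomes trivial.
\end{thm}

\begin{thm}[{Groves--Manning \cite[Section~4]{GM2}}]\label{thm:wide}
Let $H<\Pi$ be relatively quasiconvex. Let $D_1,\dots,D_s$ represent its conjugacy classes of infinite maximal parabolic subgroups, each conjugated into some $P_{j(i)}$. There is a finite set $E\subset\Pi$ such that the image of $H$ is relatively quasiconvex in every sufficiently long filling with $D_iN_{j(i)}\cap E\subset D_i$ for all $i$.
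\end{thm}

The third result combines the height reduction theorem of Agol, Groves and Manning with Wise's malnormal special quotient theorem. The \emph{height} of a quasiconvex subgroup is a non-negative integer which vanishes exactly when the subgroup is finite.

\begin{thm}[{\cite[Appendix]{Agol}, \cite{Wise,AGM}}]\label{thm:height}
Let $\Pi$ be hyperbolic and virtually compact special, and let $H<\Pi$ be infinite and quasiconvex. There is an almost malnormal collection of quasiconvex subgroups $R_1,\dots,R_s$, each virtually contained in a conjugate of $H$, and there are subgroups $R_i'<R_i$ of finite index, with the following property. Every sufficiently long filling of $(\Pi,\{R_i\})$ whose kernels have finite index in the $R_i'$ is hyperbolic and virtually compact special, and in it the image of $H$ is quasiconvex of strictly smaller height.
\end{thm}

\begin{prop}\label{prop:quotient}
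Let $\mathcal F\subset\Gamma\setminus\{1\}$ be finite. There are an odd prime $k$ and a quotient $\oG$ of $\Gamma$, in which no element of $\mathcal F$ is trivial, such that:
\begin{enumerate}
\item $\oG$ acts on a locally finite tree $\oT$, transitively on vertices and with finite stabilisers. Each edge is inverted by some element, and no image of a half-turn fixes a vertex.
\item The image of each cusp group $P$ is $\oP=P/\langle m^k,w^k\rangle$.
\item If $P_1,\dots,P_n$ represent the conjugacy classes of cusp groups, then the collection $\oP_1,\dots,\oP_n$ is almost malnormal.
\end{enumerate}
\end{prop}
\begin{proof}
The lattice $\Gamma$ is hyperbolic relative to the $P_j$. The subgroup $H$ from Lemma~\ref{lem:tree} is undistorted, hence relatively quasiconvex \cite[Theorem~1.5]{Hruska}. For a large prime $k$, let $\Gamma_1$ be the filling with kernels $N_j=\langle m^k,w^k\rangle$. The groups $P_j/N_j$ are two-ended. So by Theorem~\ref{thm:osin}, $\Gamma_1$ is hyperbolic, it satisfies (2) and (3), and $\mathcal F$ survives in it.

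The group $\Gamma_1$ has finite index in the Coxeter group obtained from $W$ by adding the relations $(f_ib_i)^{2k}=(b_{i-2}b_{i+2})^{2k}=1$. Being hyperbolic, it is virtually compact special \cite{NR,HW2}.

By Lemma~\ref{lem:tree}(4), each $D_i$ in Theorem~\ref{thm:wide} lies in $\langle m,w\rangle$, and the quotient $\langle m,w\rangle/D_i$ is free abelian. An element of $D_iN_{j(i)}$ is divisible by $k$ in this quotient. So the hypothesis of that theorem holds for large $k$. The image of $H$ in $\Gamma_1$ is therefore relatively quasiconvex. As the peripheral subgroups are two-ended, it is quasiconvex.

We continue inductively. Suppose that $\Gamma_t$ has all the properties just established for $\Gamma_1$, and that the kernel of $\Gamma\to\Gamma_t$ is generated by elements which fix vertices of $T$. This last condition holds for $t=1$, since $\langle m,w\rangle$ fixes a vertex. It implies that $\varphi$ descends to $\Gamma_t$.

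If the image of $H$ in $\Gamma_t$ is infinite, take the subgroups $R_i$ from Theorem~\ref{thm:height}. They have finite image under $\varphi$, whereas $\varphi$ has finite kernel on each $\oP_j$. So the $R_i$ and the $\oP_j$ together form an almost malnormal quasiconvex collection, and $\Gamma_t$ is hyperbolic relative to it \cite[Theorem~7.11]{Bowditch}. The $R_i$ are residually finite. Hence there are arbitrarily long fillings as in Theorem~\ref{thm:height} whose kernels lie in conjugates of the image of $H$. Apply Theorem~\ref{thm:osin} to the combined collection, with trivial kernels in the $\oP_j$. This shows that a long enough filling $\Gamma_{t+1}$ has the same properties as $\Gamma_t$, and the height of the image of $H$ has dropped.

After finitely many steps we reach a quotient $\oG=\Gamma/M$ in which $H$ has finite image. Since $M$ is generated by elements which fix vertices, $\oT=T/M$ is a tree. Its vertex stabilisers are the conjugates of the image of $H$. Now (1) follows from Lemma~\ref{lem:tree}, because $\varphi$ descends to $\oG$.
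\end{proof}

\section{Sparse singular sets which meet every cusp}\label{sec:chains}

This section proves the following.

\begin{thm}\label{thm:cover}
For every finite set $\mathcal F\subset\Gamma$ of elements of infinite order, there is a good subgroup $K<\Gamma$ which contains no conjugate of an element of $\mathcal F$.
\end{thm}

Apply Proposition~\ref{prop:quotient} to the squares of the elements of $\mathcal F$, and fix the resulting $k$, $\oG$ and $\oT$.

\subsection{Lines, assemblies and chains}
A \emph{line} is an element $\ell$ of the $\oG$--set $\bigsqcup_j\oG/\oP_j$. Its stabiliser $\oP_\ell$ is the image of a cusp group. We think of $\ell$ as running along the axis of $c$ in $\oT$. The elements $m,w$ now have order $k$, and they fix this axis pointwise.

Since $k$ is odd, the involutions in $\oP_\ell$ are exactly the elements $xm^hc^j$, that is, the images of its half-turns. The \emph{colour} of such an involution is its image in the dihedral group $\oP_\ell/\langle c,w\rangle$. So each line has $k$ colours. Every involution in $\oP_\ell$ inverts an edge of the axis. These edges occur periodically, and each is inverted by one involution of every colour.

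Only finitely many lines pass through a given vertex. Two distinct lines cannot share a ray, because the action is proper and their stabilisers have finite intersection. By cocompactness there is a number $D\geq1$ such that
\begin{equation}\label{eq:overlap}
\text{two distinct lines have at most $D$ edges in common.}
\end{equation}
Fix $N>10D$ which exceeds the translation length on $\oT$ of every element of $\mathcal F$.

We describe subgroups of $\oG$ by their quotient graphs. Fix a vertex $v_0$. An \emph{assembly} consists of finitely many copies of $v_0$, each with a \emph{port} for every edge at $v_0$, together with gluings which use each port at most once. A gluing from a port $e'$ to a port $e$ is an element $g\in\oG$ with $ge'=e$ and $gv_0\neq v_0$. The gluing in the opposite direction is $g^{-1}$. We allow two kinds:
\begin{itemize}
\item a \emph{joint} glues two distinct ports;
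\item a \emph{cap} glues a port to itself, by an involution from some $\oP_\ell$.
\end{itemize}
The copies of $v_0$ and the joints form a graph, in which we measure distance and girth. Finite covers of this graph inherit the structure of an assembly. Any finite subtree of $\oT$ gives an assembly. Conversely, by composing gluings, any path in an assembly can be \emph{developed} into $\oT$, uniquely up to $\oG$.

An assembly is \emph{complete} if all ports are used. It is \emph{sparse} if distinct caps are at distance at least $N$. A connected complete assembly is the quotient of $\oT$ by its holonomy group $\oK<\oG$. This group has finite index and acts freely on vertices. The caps are the images of the edges which it inverts.

In each copy of $v_0$, every line through $v_0$ gives a strand between two ports. The gluings connect these strands into \emph{chains}. At a cap with involution $y$, the strand of $\ell$ is connected to that of $y\ell$. If $y\ell=\ell$, we say that the chain \emph{ends} there, and the colour of this end is the colour of $y$. Colours at different places on a chain are compared by developing the chain along a line.

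In a complete assembly, each chain is either a \emph{cycle} or an \emph{arc} with two ends. An arc is \emph{good} if its ends have different colours. If the assembly is connected, then the chains correspond to the $\oK$--orbits of lines, and the chain of $\ell$ is the quotient of its axis by $\oK\cap\oP_\ell$.

\begin{prop}\label{prop:assembly}
There is a complete sparse assembly in which every chain is a good arc.
\end{prop}

\subsection{Spare parts}
We first build assemblies in which all arcs are good, but cycles are allowed. They will contain the parts needed to remove cycles later.

A \emph{pattern} consists of an edge $e$ of $\oT$ and, for each line through $e$, two different colours, one for each side of $e$. There are finitely many patterns up to $\oG$. A joint \emph{realises} a pattern if it is at distance at least $N$ from all caps, and it can be developed onto $e$ so that the following holds. On each side, the chain of each line through $e$ reaches an end of the prescribed colour without returning to the joint.

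\begin{lem}\label{lem:spare}
Each pattern is realised in some complete sparse assembly all of whose arcs are good.
\end{lem}
\begin{proof}
Follow each line $\ell$ through $e$, in each direction, for at least $N$ edges. Stop just before an edge inverted by an involution of $\oP_\ell$. The union of these segments with $e$ is a finite subtree, which we view as an assembly. By \eqref{eq:overlap}, the segments are disjoint outside the $D$--neighbourhood of $e$. Cap each of them by the involution of the prescribed colour. The result is sparse, the joint $e$ realises the pattern, and the chains through $e$ are good arcs.

The involution $y$ of a cap placed on $\ell$ may preserve other lines $\ell'$, and so create further ends. Starting from the cap, such a line leaves the subtree within $D$ edges. Extend the subtree along $\ell'$ by at least $N$ more edges. Stop at a port whose edge is inverted by an involution $z\in\oP_{\ell'}$, and choose $z$ to have a different colour from $y$. Do this for every cap and every such line. By \eqref{eq:overlap}, the terminal ports are distinct and unused.

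Now take two copies of this assembly, and join the two copies of each terminal port using its element $z$. The chain of $\ell'$ becomes an arc whose ends develop to $y$ and $zyz^{-1}$. Distinct reflections in a dihedral group of order $2k$ do not commute, since $k$ is odd. So this arc is good. At this stage every chain with an end is a good arc, and the assembly is still sparse.

To complete it, attach to every unused port a full branch of $\oT$ of depth $N$. Then take two copies of the result, and join corresponding unused ports by any element that inverts the relevant edge. This preserves sparseness and creates no new ends.
\end{proof}

\begin{lem}\label{lem:long}
In a complete sparse assembly, every cycle is at least as long as the girth.
\end{lem}
\begin{proof}
A cycle traces a closed walk in the graph which backtracks only at caps. If it meets no cap, the claim is clear. The same is true if it visits the same cap twice in succession, since the walk between these visits is a non-trivial loop without backtracking.

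Otherwise the caps divide the walk into reduced paths of length at least $N$. At a cap with involution $y$, the walk arrives along a line $\ell$ and leaves along $y\ell\neq\ell$. By \eqref{eq:overlap} it retraces at most $D$ edges. As $N>2D$, cancelling these leaves a non-trivial cyclically reduced closed walk.
\end{proof}

\subsection{Removing the cycles}
\begin{proof}[Proof of Proposition~\ref{prop:assembly}]
Let $\mathcal A_0$ be the disjoint union of the assemblies from Lemma~\ref{lem:spare}, one for each orbit of patterns. Choose $r\geq N$ so that the chains through each realising joint stay within distance $r$ of it.

Let $\mathcal A\to\mathcal A_0$ be a cover, of some degree $n$, whose girth $g$ is very large. Then $\mathcal A$ is sparse, its arcs are good, and each pattern is realised by at least $n$ joints. By Lemma~\ref{lem:long} it has at most $Cn/g$ cycles, where $C$ depends only on $\mathcal A_0$. Choose a set $J$ of at most $Cn/g$ joints which meets every cycle.

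\smallskip
\textit{Choosing colours.} Cut all joints in $J$. The chains through them fall into segments. Each extremity of a segment is either an end or a \emph{loose end} at a cut. Colour the loose ends so that
\begin{enumerate}
\item[(a)] the two extremities of each segment have different colours, and
\item[(b)] two loose ends which face each other across a cut have different colours.
\end{enumerate}
Each loose end is subject to two constraints and $k\geq3$, so this can be done greedily.

Let $j\in J$ have ports $j^-,j^+$, and develop it onto an edge. For each line through this edge, assign the colour of its loose end at $j^-$ to the $+$ side, and the colour of its loose end at $j^+$ to the $-$ side. By (b), this is a pattern.

\smallskip
\textit{Regluing.} For each $j\in J$ choose a joint $\hat\jmath$ of $\mathcal A$ which realises this pattern. We require that the balls of radius $r+1$ about the chosen joints be pairwise disjoint and miss $J$. Each joint of $J$, and each earlier choice, rules out a bounded number of candidates. There are $n$ candidates and $|J|\leq Cn/g$, so the choice is possible when $g$ is large.

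Cut each $\hat\jmath$ as well. Join $j^-$ to $\hat\jmath^{\,+}$ and $\hat\jmath^{\,-}$ to $j^+$, using the developments of $j$ and $\hat\jmath$ onto the same edge. Each loose end is now continued to an end of the colour assigned to it. So by (a), every chain through a new joint is a good arc. Every other chain is a chain of $\mathcal A$ which misses $J$. It is therefore not a cycle, so it is a good arc.

Finally, a path between two caps which uses a new joint has length at least $N$. Indeed, on the side coming from $\hat\jmath$ there is no cap and no other new joint at distance less than $N$. So the new assembly is sparse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take a component of the assembly from Proposition~\ref{prop:assembly}, and pass to a connected cover of girth greater than $N$. It is still sparse, and its chains are still good arcs. Let $\oK$ be its holonomy group, and let $K$ be the preimage in $\Gamma$.

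For each cusp group $P$, the group $\oK\cap\oP$ is generated by two involutions of different colours. So
\[ K\cap P=\langle m^k,w^k,x',x''\rangle, \]
where $x',x''$ are half-turns with $x'x''=m^hc^j$, $j\neq0$ and $h\not\equiv0\pmod k$. This has the form required in Definition~\ref{def:good}, with $\Lambda=\langle m^k,m^hc^j\rangle$, because $k$ is prime.

An element of $\oK$ which fixes a point of $\oT$ has trivial square. Any other element has an axis, which projects to a closed walk that backtracks only at caps. Such a walk contains a circuit or joins two distinct caps. So the translation length is at least $N$. The image of an element of $\mathcal F$ has non-trivial square and translation length less than $N$. Hence none of its conjugates lies in $\oK$.
\end{proof}

\section{Large pillowcases from dihedral covers}\label{sec:dihedral}

The pillowcases produced so far are long and thin. We correct their shape with one more cover.

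Let $\Sigma\to F$ be the double cover branched at the six cone points. It defines a character $\sgn\colon\Gamma\to\Delta\to\{\pm1\}$, which is $-1$ on half-turns and $+1$ on all elements $m,c,w$. A \emph{cocycle} is a map $u\colon\Gamma\to\ZZ$ with $u(gh)=u(g)+\sgn(g)u(h)$. The cocycles form a finitely generated free abelian group $U$.

\begin{lem}\label{lem:cocycles}
For every cusp group, the restrictions of cocycles span $\operatorname{Hom}(\langle m,c\rangle,\QQ)$.
\end{lem}
\begin{proof}
The preimage of a slit $e$ in $\Sigma$ is a non-separating simple closed curve $\hat e$. The group $\Gamma^+=\ker(\sgn)$ is the fundamental group of the complement in $\Sigma\times B$ of the tori $\hat e\times a$, where $e$ and $a$ have the same type. Since $\Gamma=\Gamma^+\rtimes\langle x\rangle$, any homomorphism $\Gamma^+\to\ZZ$ which is negated by the hyperelliptic involution of $\Sigma$ extends to a cocycle. We give two such homomorphisms for the cusp at $\hat e\times a$.

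First, pull back a class in $H^1(\Sigma;\ZZ)$ which is non-zero on $\hat e$. It vanishes on $m$ but not on $c$.

Second, let $B'\subset B$ be a subsurface bounded by all curves of the type of $a$. The boundary of $\hat e\times B'$ consists of removed tori, so the intersection number with $\hat e\times B'$ is defined on $\Gamma^+$. It takes the value $\pm1$ on $m$. The hyperelliptic involution preserves the orientation of $\Sigma$ and reverses that of $\hat e$, so it negates this homomorphism.
\end{proof}

Fix a $\Gamma$--invariant family of disjoint horoballs, one for each cusp group. We measure translations in cusp groups on their boundaries.

\begin{prop}\label{prop:dihedral}
Let $K$ be good. There is $\eta>0$ such that for every large prime $p$ there is a good subgroup $K_p<K$ of index $p$ with the following properties.
\begin{enumerate}
\item Each cusp of $\HH^4/K$ is covered by exactly one cusp of $\HH^4/K_p$. Their lattices $\Lambda_p<\Lambda$ have index $p$, and every non-zero vector in $\Lambda_p$ has length at least $\eta\sqrt p$.
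\item Each half-turn in $K$ fixes exactly one point of $K/K_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the finitely many lattices $\Lambda$ which represent the cusps of $K$. Choose $u\in U/pU$ uniformly at random. For large $p$, Lemma~\ref{lem:cocycles} shows that its restriction to each $\Lambda$ is a uniformly random homomorphism to $\ZZ/p$. So $u$ kills a given vector of $\Lambda\setminus p\Lambda$ with probability $1/p$.

In each $\Lambda$, mark the non-zero vectors of length less than $\eta\sqrt p$, and also a generator of $\Lambda\cap\langle c\rangle$. For large $p$, no marked vector lies in $p\Lambda$, and there are at most $C\eta^2p$ of them in total, where $C$ depends only on $K$. Fix $\eta$ with $C\eta^2<1$. Then some $u$ kills no marked vector.

Let $K$ act on $\ZZ/p$ by $g\cdot z=\sgn(g)z+u(g)$, and let $K_p$ be the stabiliser of a point. Each $\Lambda$ acts transitively by translations, with kernel $\Lambda_p$. This gives (1). A half-turn acts as a reflection, which gives (2).

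It remains to see that $K_p$ is good. Since $w$ commutes with a half-turn, $u(w)=0$. So the stabiliser of any point of $\ZZ/p$ in $K\cap P$ is $(\Lambda_p\rtimes\langle x''\rangle)\times\langle w^n\rangle$ for some half-turn $x''$. As $u$ is non-zero on $\Lambda\cap\langle c\rangle$, we have $\Lambda_p\cdot\langle c\rangle=\Lambda\cdot\langle c\rangle=\langle m,c\rangle$.
\end{proof}

\section{The metric}\label{sec:metric}

\subsection{Opening cone angles, and closing cusps}
Let $V\subset\HH^4$ be a plane. In cylindrical coordinates about $V$, the hyperbolic metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,g_V$. For a smooth function $\alpha$ with values in $[1,2]$, put
\[ g_\alpha=dr^2+\alpha^2\sinh^2r\,d\theta^2+\cosh^2r\,g_V . \]
If $\alpha=2$ near $V$, then $g_\alpha$ descends to a smooth hyperbolic metric near $V$ on the quotient by the half-turn.

\begin{lem}\label{lem:open}
For every $\epsilon>0$ there is $\delta>0$ with the following property. At any point where $r\geq1$ and $|\nabla\alpha|,|\nabla^2\alpha|\leq\delta$ in the hyperbolic metric, the sectional curvatures of $g_\alpha$ lie in $(-1-\epsilon,-1+\epsilon)$.
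\end{lem}
\begin{proof}
Let $\alpha_0$ be the value of $\alpha$ at the point. The metric $g_{\alpha_0}$ is locally hyperbolic, and
\[ g_\alpha-g_{\alpha_0}=(\alpha^2-\alpha_0^2)(\sinh r\,d\theta)^2. \]
The unit form $\sinh r\,d\theta$ has bounded covariant derivatives on $\{r\geq1\}$. So the $2$--jets of the two metrics at the point are uniformly bounded and differ by $O(\delta)$.
\end{proof}

\begin{lem}\label{lem:close}
Let $g_n$ be a smoothly convergent sequence of metrics on $S^2$, let $\lambda_n\to\infty$, and let $\mu_n>0$. For large $n$, the metric
\[ dt^2+e^{-2t}\big(\lambda_n^2g_n+\mu_n^2dy^2\big)\qquad\text{on }[0,1]\times S^2\times S^1 \]
extends smoothly over a copy of $D^3\times S^1$ attached at $t=1$. The extensions have volume $O(\lambda_n^2\mu_n)$, and their sectional curvatures tend to $-1$ uniformly.
\end{lem}
\begin{proof}
Put $r=\log(2\lambda_n)-t$, and define $r_n$ by $2r_n=\log(2\lambda_n)-1$. Let $\chi\colon\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Write $\chi_n=\chi(r/r_n)$, and let $g_{S^2}$ be the unit round metric. For $0\leq r\leq 2r_n+1$ consider
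\[ dr^2+\Big(\frac{e^r-\chi_ne^{-r}}2\Big)^2\big(\chi_ng_{S^2}+(1-\chi_n)g_n\big)+\Big(\frac{e^r+\chi_ne^{-r}}2\Big)^2\frac{\mu_n^2}{\lambda_n^2}\,dy^2 . \]
For $r\geq2r_n$ this is the given metric. For $r\leq r_n$ it is a hyperbolic tube around a closed geodesic. The volume bound follows by integrating in $r$.

Now take a point with $r=r_0\geq r_n$. Rescale local coordinates on $S^2$ by $e^{r_0}$, and rescale $y$ by $e^{r_0}\mu_n/\lambda_n$. The metrics $\chi_ng_{S^2}+(1-\chi_n)g_n$ lie in a compact family, and their $r$--derivatives tend to zero. So in these coordinates the $2$--jet of our metric differs by $o(1)$ from that of $dr^2+e^{2(r-r_0)}g_0$, where $g_0$ is a constant Euclidean metric from a compact set. The latter metric is hyperbolic.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon<1$. Let $L\geq1$ be a large number, which will depend only on $\epsilon$, and put $R=2L+1$. Choose the invariant horoballs so that they are pairwise more than $2R$ apart and carry at most the fraction $\epsilon/10$ of the volume of $\HH^4/\Gamma$. Let $\mathcal N\subset\HH^4$ be the complement of their interiors. If the fixed plane of a half-turn comes within $R$ of a horoball, then the half-turn preserves that horoball.

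\smallskip
\textit{Choosing the cover.} The group $\Gamma$ acts cocompactly on $\mathcal N$. So, up to conjugacy, there are finitely many pairs of distinct half-turns $x,x'$ whose fixed planes both come within $R$ of one point of $\mathcal N$. The products $xx'$ have infinite order, since finite subgroups of $\Gamma$ have order at most two. Apply Theorem~\ref{thm:cover} to these products to obtain $K$. Then apply Proposition~\ref{prop:dihedral} to obtain $\eta$ and the groups $K_p$.

Call the fixed planes of the half-turns in $K_p$ \emph{singular}. Their $R$--neighbourhoods are disjoint within $\mathcal N$. Define $t_p$ by
\[ e^{2t_p+2L}=\eta\sqrt p/8 . \]
In each horoball let $t$ denote the distance to its boundary, and discard the part where $t>t_p+1$.

\smallskip
\textit{Opening the cone angles.} For large $p$, choose a smooth non-decreasing function $\sigma$ with
\[ \sigma(t)=t\ \text{ for }t\leq0,\qquad \sigma(t)=2t_p\ \text{ for }t\geq t_p,\qquad \sigma(t)\geq t\ \text{ for }t\leq t_p+1, \]
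whose first two derivatives are bounded by an absolute constant. Let $V$ be a singular plane, and let $r$ be the distance to $V$. Put
\[ \tau_V=\log\sinh r+t-\sigma(t) \]
in the horoballs preserved by the half-turn about $V$, and $\tau_V=\log\sinh r$ elsewhere. With $\chi$ as in the proof of Lemma~\ref{lem:close}, let
\[ \alpha_V=1+\chi(\tau_V/L). \]
Then $\alpha_V=2$ on $\{r\leq1\}$. On $\{r\geq1\}$ the first two derivatives of $\tau_V$ are bounded by an absolute constant, so those of $\alpha_V$ are $O(1/L)$. We fix $L$ so that Lemma~\ref{lem:open} applies.

The supports of the functions $\alpha_V-1$ are pairwise disjoint. Indeed, outside the horoballs preserved by its half-turn, the support for $V$ lies within $R$ of $V$. So it meets no other horoball, and there is no overlap in $\mathcal N$. In a horoball preserved by the half-turn, write the hyperbolic metric as
\[ dt^2+e^{-2t}(d\rho^2+\rho^2d\theta^2+dy^2),\qquad V=\{\rho=0\}. \]
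Then $\sinh r=\rho e^{-t}$, so $\tau_V=\log\rho-\sigma(t)$. The support therefore lies in $\{\rho\leq\eta\sqrt p/8\}$. The singular planes in this horoball sit over a coset of $\frac12\Lambda_p$, so their Euclidean distances are at least $\eta\sqrt p/2$.

We may thus replace the hyperbolic metric by $g_{\alpha_V}$ near each singular plane $V$. The result is $K_p$--invariant. It descends to a smooth metric on the manifold underlying the truncated orbifold $\HH^4/K_p$, with curvatures in $(-1-\epsilon,-1+\epsilon)$.

\smallskip
\textit{Closing the cusps.} For $t_p\leq t\leq t_p+1$ we have
\[ \tau_V=\log(\rho/\sqrt p)+\log(8/\eta)+2L . \]
So on this part of a cusp the metric is $dt^2+e^{-2t}(p\,g_p+dy^2)$. Here $g_p$ is a smooth metric on $S^2$. It is obtained from the flat pillowcase with lattice $\Lambda_p/\sqrt p$ by changing the discs of radius $\eta/8$ about the cone points, in a way which does not depend on $p$.

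The number of cusps is independent of $p$. For each cusp, the lattices $\Lambda_p/\sqrt p$ have constant covolume and no non-zero vector shorter than $\eta$. So along a subsequence of primes they converge for all cusps. The metrics $g_p$ then converge smoothly, after pulling back by diffeomorphisms.

Since $\lambda_p=e^{-t_p}\sqrt p$ is a constant multiple of $p^{1/4}$, Lemma~\ref{lem:close} applies. For large $p$ in the subsequence we obtain a metric on $X=X_{K_p}$ with all curvatures in $(-1-\epsilon,-1+\epsilon)$. By Proposition~\ref{prop:bundle}, $X$ is a surface bundle over a finite cover of $B$. The fibre has genus at least $2$, because $X$ is aspherical and $\pi_1(X)$ contains no $\ZZ^2$.

\smallskip
\textit{Volume.} Let $v=\operatorname{Vol}(\HH^4/K)$. Opening the cone angles multiplies the volume form by a factor in $[1,2]$. Hence $\operatorname{Vol}(X)\geq 9pv/10$, and the truncated horoballs contribute at most $\epsilon pv/5$. The fillings contribute $O(pe^{-3t_p})=o(p)$. By Proposition~\ref{prop:dihedral}(2), the $R$--neighbourhood of the singular set in $\mathcal N/K_p$ injects into $\mathcal N/K$, so its volume is at most $2v$ in the new metric. Everywhere else the metric is hyperbolic. This proves the last assertion for large $p$.
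\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $X$ from Theorem~\ref{thm:main}, and rescale so that its curvatures lie in $[-\kappa^2,-1]$ with $3\kappa<3+\epsilon$. Then $\pi_1(X)$ is hyperbolic with boundary $S^3$. The Hausdorff dimension of the visual metric on the boundary equals the volume entropy, which is at most $3\kappa$. This gives (2).

By \cite[Theorem~1.2]{FM}, the monodromy $\pi_1(S')\to\Mod(S)$ has finite, hence trivial, kernel and convex cocompact image. By \cite[Theorem~1.1]{FM}, the circle $\partial\pi_1(S')$ embeds equivariantly in $\PMF(S)$, and the Teichm\"uller geodesics joining its points project into a compact subset of moduli space. So its points are cobounded, which gives (1).
\end{proof}

\end{document}
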